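\documentclass[oneside,11pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amssymb,mathtools,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Bernoullicity of algebraic actions]{Bernoullicity of Algebraic Actions beyond Elementary Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that completely positive entropy implies the Bernoulli property for all algebraic actions of amenable residually poly-$\Z$ groups, a class which contains groups of intermediate growth. For an arbitrary left-orderable amenable group we prove that every intrinsically ergodic principal algebraic action is Bernoulli, provided that its defining polynomial has a leading term. No expansiveness or homoclinic points are assumed. The proofs use a dimension-free bound on covering radii of lattices, which follows from the solution of the slicing problem.
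\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a countable amenable group, let $M$ be a countable left module over the group ring $\Z\Gamma$, and put $\T=\mathbb{R}/\Z$. The formula $(\gamma x)(a)=x(\gamma^{-1}a)$ defines an action of $\Gamma$ by automorphisms of the compact group $X=\widehat M=\operatorname{Hom}(M,\T)$. We always equip such an \emph{algebraic action} with the Haar probability measure $\mu$. For $f\in\Z\Gamma$ and $M=\Z\Gamma/\Z\Gamma f$ one obtains the \emph{principal} action $\lambda_f$. An action has \emph{completely positive entropy} if all its nontrivial measurable factors have positive entropy. It is \emph{Bernoulli} if it is measurably conjugate to the shift on a product $(B,\beta)^\Gamma$ of standard probability spaces.

An algebraic action of finite entropy has completely positive entropy exactly when it is intrinsically ergodic \cite[Theorem 8.6]{CL}. Li and Schmidt \cite{LS} showed that every intrinsically ergodic principal action is conjugate to an explicit finite-valued process. The best symbolic representation one can hope for is by an \emph{independent} process.

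For $\Gamma=\Z$, completely positive entropy does imply Bernoullicity of algebraic actions. This is due to Katznelson \cite{Ka} for tori, and to Lind \cite{Lind} and Miles and Thomas \cite{MT} in general. Ward \cite{Wa} treated expansive $\Z^2$-actions, and Rudolph and Schmidt \cite{RuS} proved the theorem for $\Z^d$, using the commutative algebra of Laurent polynomials. The corresponding question for amenable groups is recorded in \cite{Ha}. For noncommutative groups, special families of principal actions are known to be Bernoulli or factors of Bernoulli shifts \cite{Ha,LiS,LL}. These results rest on a suitably decaying inverse of $f$, which need not exist even for $\Gamma=\Z$.

A group is \emph{poly-$\Z$} if it has a finite subnormal series with infinite cyclic quotients. It is \emph{residually poly-$\Z$} if its homomorphisms to such groups separate points.

\begin{theorem}\label{t:main}
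Let $\Gamma$ be a countably infinite amenable group which is residually poly-$\Z$. Then every algebraic $\Gamma$-action with completely positive entropy is Bernoulli.
\end{theorem}

The module is arbitrary, the entropy may be infinite, and the ring $\Z\Gamma$ need not be Noetherian. Besides the Heisenberg group, $\Z\wr\Z$ and the free solvable groups, Theorem \ref{t:main} covers Grigorchuk's torsion-free group of intermediate growth, which is not elementary amenable (Example \ref{e:Grig}).

For principal actions we can move the residual hypothesis from the group to the polynomial.

\begin{definition}\label{d:leading}
A \emph{cyclic series} in $\Gamma$ consists of subgroups $\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_l=\Gamma$, with $\Gamma_0$ normal in $\Gamma$, and of elements $t_i$ with $\Gamma_i=\Gamma_{i-1}\rtimes\langle t_i\rangle$ and $\langle t_i\rangle\cong\Z$. Write a nonzero $f\in\Z\Gamma_i$ as $\sum_{j\le j_0}t_i^jf_j$ with $f_j\in\Z\Gamma_{i-1}$ and $f_{j_0}\ne0$, and call $f_{j_0}$ its \emph{leading coefficient}. A nonzero $f\in\Z\Gamma$ \emph{has a leading term} if taking leading coefficients $l$ times produces an element $c\gamma$ with $c\in\Z$ and $\gamma\in\Gamma_0$.
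\end{definition}

For example, $f$ has a leading term if some homomorphism $\Gamma\to\Z$ attains its maximum on $\supp(f)$ only once, or if some homomorphism to a poly-$\Z$ group is injective on $\supp(f)$. No condition is imposed on $\Gamma_0$.

\begin{theorem}\label{t:principal}
Let $\Gamma$ be a countably infinite left-orderable amenable group. Suppose that $f\in\Z\Gamma$ has a leading term for a cyclic series in some subgroup containing $\supp(f)$. If $\lambda_f$ is intrinsically ergodic, then it is Bernoulli.
\end{theorem}

The entropy of $\lambda_f$ is the logarithm of the Fuglede--Kadison determinant $\det f$ \cite{LT}. The Ornstein--Weiss isomorphism theorem \cite{OW} therefore gives the following classification.

\begin{corollary}
Two intrinsically ergodic principal $\Gamma$-actions $\lambda_f$ and $\lambda_g$, each covered by Theorem \ref{t:main} or \ref{t:principal}, are measurably conjugate if and only if $\det f=\det g$.
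\end{corollary}

In Section \ref{s:shadow} we reduce Bernoullicity to a shadowing property, in the spirit of weak specification \cite{Lind2} and almost block independence \cite{RuS}. The main step, Theorem \ref{t:step}, carries this property from a group $K$ to $K\rtimes\Z$. The obstruction to joining two orbit segments is a lattice of characters. We show that a sublattice of small covolume would produce a factor of small entropy; this replaces Katznelson's Diophantine lemma. The rank of the lattice grows with the F{\o}lner sets of $K$, over whose size we have no control, so all estimates must be free of the dimension. They are supplied by the work of Regev and Stephens-Davidowitz \cite{RSD} together with the slicing theorem of Klartag and Lehec \cite{KL}. In Section \ref{s:gap} we exclude factors of small entropy and complete the proofs.

\section{Rank and entropy of modules}

From now on all acting groups are countable, amenable and left-orderable; the trivial group is allowed. Residually poly-$\Z$ groups are left-orderable. We write $F\to\infty$ if $F$ runs through nonempty finite subsets of the group in question and $|F\gamma\triangle F|/|F|\to0$ for every $\gamma$.

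The rings $\Z\Gamma$ and $\F_p\Gamma$ have no zero divisors \cite[Chapter 13]{Pa}. By amenability they are left and right Ore domains \cite{Ta}. Over each of these rings, therefore, the torsion elements of a module form a submodule, rank is additive, and finitely generated torsion-free modules embed in free modules of finite rank. We denote the rank over $\Z\Gamma$ by $\rk_\Gamma$.

\begin{lemma}[cf. \cite{El}]\label{l:rank}
Let $D$ be a finite subset of a $\Z\Gamma$-module, and let $\rho=\rk_\Gamma(\Z\Gamma D)$. The abelian group generated by $FD$ has rank at least $\rho|F|$, and its rank is $(\rho+o(1))|F|$ as $F\to\infty$.
\end{lemma}

\begin{proof}
Let $D_0\subset D$ be a maximal $\Z\Gamma$-independent subset. Then $FD_0$ consists of $\rho|F|$ independent elements. For $d\in D\smallsetminus D_0$ choose $g\ne0$ with $gd\in\Z\Gamma D_0$. For all but $o(|F|)$ elements $\gamma\in F$, the element $\gamma g$ is supported in $F$ and $\gamma gd$ lies in the span of $FD_0$. The elements $\gamma g$ are linearly independent, so $Fd$ adds only $o(|F|)$ to the rank.
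\end{proof}

Let $h_\Gamma(M)$ be the entropy of the $\Gamma$-action on $(\widehat M,\mu)$. It coincides with the topological entropy \cite{De}, it is continuous under increasing unions of submodules, and
\begin{equation}\label{eq:add}
h_\Gamma(M)=h_\Gamma(N)+h_\Gamma(M/N)
\end{equation}
for every submodule $N$ \cite{Li}. Finitely generated torsion modules have finite entropy, by \eqref{eq:add} and \cite[Lemma 3.1]{LS}. A nonzero left ideal of $\F_p\Gamma$ contains a copy of $\F_p\Gamma$, so it has entropy $\log p$ and the quotient by it has entropy zero.

We call $M$ \emph{completely positive} if $h_\Gamma(N)>0$ for all nonzero submodules $N$. This holds if the action on $\widehat M$ has completely positive entropy. We say that $M$ has an \emph{entropy gap} if these numbers $h_\Gamma(N)$ have a positive lower bound.

For $w\in M$, a finite partition $\alpha$ of $\T$ and a finite set $E\subset\Gamma$, let $\alpha_w^E$ be the partition of $\widehat M$ which records the atoms of $\alpha$ containing the points $x(\gamma w)$, $\gamma\in E$. The infimum rule for Shannon entropy \cite{DFR} gives
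\begin{equation}\label{eq:inf}
h_\Gamma(\Z\Gamma w)=\sup_\alpha\inf_{E\ne\varnothing}H(\alpha_w^E)/|E|.
\end{equation}
Here it suffices to use partitions into arcs whose endpoints are null for the law of $x(w)$.

\begin{lemma}\label{l:subgroup}
Let $K\subset\Gamma$ be a subgroup, and suppose that the cosets $K\gamma_1,\dots,K\gamma_b$ are distinct. Then
\[
b\,h_\Gamma(\Z\Gamma w)\le h_K\Bigl(\sum\nolimits_i\Z K\gamma_iw\Bigr)\quad\text{for every }w\in M.
\]
In particular, complete positivity and entropy gaps persist under restriction to subgroups.
\end{lemma}

\begin{proof}
Use $E=F\{\gamma_1,\dots,\gamma_b\}$ in \eqref{eq:inf} and let $F\to\infty$ in $K$.
\end{proof}

The next lemma is a Shannon version of one half of Peters' formula \cite{Pe}; compare \cite{BV}. We write $\|s\|$ for the distance of $s\in\T$ from $0$.

\begin{lemma}\label{l:sums}
Let $w\in M$ and $0<\kappa<h_\Gamma(\Z\Gamma w)$. There exists $q\ge1$ such that independent variables $c_\gamma$, uniform on $\{-q,\dots,q\}$, satisfy
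\[
H\Bigl(\sum\nolimits_{\gamma\in E}c_\gamma\,\gamma w\Bigr)\ge\kappa|E|-\log2\quad\text{for every finite }E\subset\Gamma.
\]
\end{lemma}

\begin{proof}
Choose $\alpha$ as above and $\delta>0$ with $H(\alpha_w^E)\ge(\kappa+\delta)|E|$ for all $E$. Put $B=\{x\mid\sum_{\gamma\in E}\|x(\gamma w)\|\le\varepsilon|E|\}$. Let $x$ be Haar distributed, and let $y$ be independent of $x$ and uniform on $B$. The mutual information $I(x;x+y)$ equals $-\log\mu(B)$.

On average over $\gamma\in E$, the probability that $\alpha$ separates $x(\gamma w)$ from $(x+y)(\gamma w)$ is at most $\sqrt\varepsilon+\mu\{\operatorname{dist}(x(w),\partial\alpha)\le\sqrt\varepsilon\}$. By Fano's inequality we can thus fix $\varepsilon$, independently of $E$, so that $H(\alpha_w^E(x)\mid x+y)\le\delta|E|$. It follows that $\mu(B)\le e^{-\kappa|E|}$.

Take $q$ so large that the characteristic function $\phi$ of $c_\gamma$ satisfies $|\phi(s)|^2\le e^{-\kappa/\varepsilon}$ for $\|s\|\ge\varepsilon/2$. If $x\notin B$, then $\|x(\gamma w)\|\ge\varepsilon/2$ for at least $\varepsilon|E|$ elements $\gamma\in E$. By Parseval's identity, two independent copies of our random sum agree with probability
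\[
\int\prod\nolimits_{\gamma\in E}|\phi(x(\gamma w))|^2\,d\mu(x)\le2e^{-\kappa|E|}.
\]
The entropy of the sum is at least minus the logarithm of this probability.
\end{proof}

\section{Mean shadowing and the Bernoulli property}\label{s:shadow}

Let $X=\widehat M$, and let $\Gamma$ act on $X^\Gamma$ by $(\gamma p)_\delta=\gamma p_{\gamma^{-1}\delta}$. A \emph{field} is a random element $p$ of $X^\Gamma$ with invariant law. One should think of $p_\gamma$ as a point whose orbit is to be followed near $\gamma$. A sequence of fields $p^{(n)}$ is \emph{asymptotically constant} if $p^{(n)}_\gamma-p^{(n)}_1\to0$ in probability for every $\gamma$.

\begin{definition}
The module $M$ has \emph{mean shadowing} over $\Gamma$ if, for every asymptotically constant sequence of fields, there are random points $x^{(n)}\in X$ such that the pairs $(p^{(n)},x^{(n)})$ have invariant laws and $x^{(n)}-p_1^{(n)}\to0$ in probability.
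\end{definition}

For finite $S\subset M$ put $|x|_S=\sum_{a\in S}\|x(a)\|$. By a diagonal argument it is enough to find, for each $S$ and $\varepsilon>0$ and all large $n$, an invariant coupling with $\E|x^{(n)}-p_1^{(n)}|_S\le\varepsilon$. We usually omit the index $n$. Couplings with a common marginal are always combined relatively independently over that marginal; this preserves invariance.

We shall use the following standard construction. Attach independent uniform labels in $[0,1]$ to the elements of $\Gamma$, and let $\tau_F(\gamma)$ be the element of $\gamma F^{-1}$ with the smallest label. The probability that $\tau_F(\gamma)\ne\tau_F(1)$ is at most $|F\gamma^{-1}\triangle F|/|F|$, which tends to zero as $F\to\infty$.

\begin{lemma}\label{l:closure}
Mean shadowing passes to submodules, increasing unions and extensions. It holds for all torsion-free $\Z\Gamma$-modules and all torsion-free $\F_p\Gamma$-modules.
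\end{lemma}

\begin{proof}
Let $N\subset M$ be a submodule. A random point of $\widehat N$ can be lifted equivariantly to $X$ by using Haar measure on its fibre. This proves the assertion about unions, since every finite set $S$ lies in one member of the union.

Suppose that $M$ has mean shadowing, and let $p$ be asymptotically constant in $\widehat N$. Lift the points $p_\gamma$, conditionally independently, to points $\tilde p_\gamma\in X$, and put $q_\gamma=\tilde p_{\tau_F(\gamma)}$. If $F=F_n\to\infty$ slowly enough, then $q$ is asymptotically constant and $q_1|_N-p_1\to0$ in probability. The restriction to $N$ of a point shadowing $q$ shadows $p$.

Suppose next that $N$ and $M/N$ have mean shadowing, and let $p$ be asymptotically constant in $X$. By shadowing in $\widehat N$ and lifting, we find $x$ such that the distance of $p_1-x$ from $Y=\widehat{M/N}$ tends to zero in probability. Let $\sigma\colon X\to Y$ be a Borel nearest-point map, and set $q_\gamma=\gamma\sigma(\gamma^{-1}(p_\gamma-x))$. By invariance, $q_\gamma-(p_\gamma-x)\to0$ for each $\gamma$. Hence $q$ is asymptotically constant in $Y$. If $y$ shadows $q$, then $x+y$ shadows $p$.

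For $M=\Z\Gamma$ or $\F_p\Gamma$, the point defined by $x(\gamma)=p_\gamma(\gamma)$ shadows $p$. The last assertion now follows from the first, because finitely generated torsion-free modules embed in free ones.
\end{proof}

We need three facts from Ornstein theory for countably infinite amenable groups (\cite[Part III]{OW}; see also \cite{Ad}). Among free actions, factors of Bernoulli actions are Bernoulli; $\bar d$-limits of Bernoulli processes with a fixed finite alphabet are Bernoulli; and an action generated by an increasing sequence of Bernoulli factors is Bernoulli. Freeness will be automatic: the processes below are mixing, and a nontrivial mixing action of a torsion-free group is free.

\begin{proposition}\label{p:Bernoulli}
If $\Gamma$ is infinite and $M$ has mean shadowing, then the action on $(X,\mu)$ is Bernoulli.
\end{proposition}

\begin{proof}
Let $(y_\gamma)$ be independent Haar distributed points of $X$, and put $p_\gamma=y_{\tau_F(\gamma)}$ with $F\to\infty$. These fields are asymptotically constant, and each process $(\gamma^{-1}p_\gamma)_{\gamma\in\Gamma}$ is a factor of a Bernoulli shift. Let $x$ shadow $p$. Adding one independent Haar distributed point to $x$ and to all $p_\gamma$ changes neither $x-p_1$ nor the law of $p$. We may therefore assume that $x$ has law $\mu$.

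If $\mathcal P$ is a finite partition of $X$ with null boundaries, the probability that $\mathcal P$ separates $x$ from $p_1$ tends to zero. The $\mathcal P$-process of $(X,\mu)$ is thus a $\bar d$-limit of factors of Bernoulli shifts, and so it is Bernoulli. An increasing sequence of such partitions generates the Borel sigma-algebra.
\end{proof}

\section{Mean shadowing over cyclic extensions}

Throughout this section $\Gamma=K\rtimes\langle t\rangle$ with $\langle t\rangle\cong\Z$, and $R=\Z K$. The letter $F$ denotes a finite subset of $K$, and all intervals consist of integers.

\begin{theorem}\label{t:step}
Let $M$ be a $\Z\Gamma$-module which is torsion-free as an abelian group and has an entropy gap. If $M$ has mean shadowing over $K$, then it has mean shadowing over $\Gamma$.
\end{theorem}

\subsection{Lattices}
A \emph{lattice} is a discrete subgroup of a Euclidean space. Its determinant (that is, its covolume), its dual and its covering radius are taken in its real span, and the zero lattice has determinant $1$. A \emph{quotient} of a lattice is its orthogonal projection along the span of a sublattice. We call a lattice \emph{sparse} if all its sublattices have determinant $\ge1$, and \emph{dense} if all its quotients have determinant $\le1$. The dual of a sparse lattice is dense.

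\begin{lemma}\label{l:lattice}
There is an absolute constant $C_0$ for which the following hold.
\begin{enumerate}
\item A lattice which is not sparse has a nonzero dense sublattice.
\item A lattice generated by finitely many images of dense lattices under linear maps of norm $\le1$ is dense.
\item A dense lattice of rank $\nu$ has covering radius at most $C_0\sqrt\nu$.
\item A lattice generated by $N$ vectors of length $\le c$ has covering radius at most $c\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) take a sublattice of least determinant. In (2), each image has determinant $\le1$. Projecting along the first image and using induction, we see that the whole lattice has determinant $\le1$. Its quotients satisfy the same hypothesis, so it is dense.

A lattice is \emph{stable} if it is sparse and has determinant $1$. By \cite[Theorem 6.7]{RSD}, a stable lattice of rank $\nu$ has covering radius $O(L_\nu\sqrt\nu)$, where $L_\nu$ is the supremum of the isotropic constants of symmetric convex bodies of dimension at most $\nu$. By \cite{KL}, $\sup_\nu L_\nu<\infty$. The successive quotients in the canonical filtration of any lattice are dilates of stable lattices by increasing factors \cite{Gr}. For a dense lattice the last factor, and hence each factor, is at most $1$. The squared covering radius is subadditive along a filtration, and (3) follows.

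For (4), write a point as a real combination of the generators and round the coefficients at random, independently and without bias. The expected squared error is at most $c^2N$.
\end{proof}

\subsection{Random sums over adjacent layers}
Until the proof of Theorem \ref{t:step} we assume that $M$ is a torsion $\Z\Gamma$-module without $\Z$-torsion, generated by a set $S$ with $r$ elements, and that all its nonzero submodules have entropy at least $h_0>0$.

Let $P=(\Z\Gamma)^S$, and let $\pi\colon P\to M$ be the natural map. We give $P$ the Euclidean norm $|\cdot|$ in which the basis $\Gamma\times S$ is orthonormal, so that $\Gamma$ acts isometrically. For an interval $J$, let $P(F,J)$ be the lattice with basis $\{kt^j\mid k\in F,\ j\in J\}\times S$, and put $M_J=\sum_{j\in J}Rt^jS$.

Each $a\in S$ is annihilated by a nonzero element $\sum_{j=j_0}^{j_1}f_jt^j$ with $f_j\in R$ and $f_{j_0},f_{j_1}\ne0$. Hence $t^ia$ is $R$-torsion modulo the preceding $j_1-j_0$ translates of $a$, and also modulo the following $j_1-j_0$ translates. It follows that there is an $m\ge1$ with
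\begin{equation}\label{eq:rho}
\rho\coloneqq\rk_KM=\rk_KM_J<\infty\quad\text{whenever }|J|\ge m.
\end{equation}

For $\lambda\ge1$ consider the discrete Gaussian law on $\Z$, with weights proportional to $e^{-c^2/2\lambda^2}$. Poisson summation shows that its atoms have mass at most $1/\lambda$ and that its variance is at most $\lambda^2$. Let $c$ be a random element of $P(F,J)$ whose coordinates are independent with this law, and put $\xi(F,J)=\pi c$. For each fixed $u\in P(F,J)$, direct computation of the relative entropy gives
\begin{equation}\label{eq:KL}
D\bigl(\operatorname{law}(c+u)\,\big\|\,\operatorname{law}(c)\bigr)=|u|^2/2\lambda^2.
\end{equation}
The function $F\mapsto H(\xi(F,J))$ is monotone, subadditive and left invariant. By the Ornstein--Weiss lemma the limit
\[
H_\lambda(n)=\lim_{F\to\infty}H(\xi(F,J))/|F|,\qquad n=|J|,
\]
exists. Translation by powers of $t$ shows that it depends only on the length of $J$.

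\begin{lemma}\label{l:bounded}
For each $n\ge m$, the difference $H_\lambda(n)-\rho\log\lambda$ is nonnegative and bounded in $\lambda\ge1$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:rank}, some $\rho|F|$ basis vectors of $P(F,J)$ have independent images in $M$. Conditioning on the other coordinates of $c$ gives the lower bound.

For the upper bound, choose $nr-\rho$ elements of $\ker\pi$ which are $R$-independent and supported on the layers in $J$. Those of their $K$-translates which lie in $P(F,J)$ span a subspace of codimension $\nu=(\rho+o(1))|F|$. They generate a lattice of covering radius $O(\sqrt{|F|})$, by Lemma \ref{l:lattice}(4). Project $c$ to the orthogonal complement and record the integer parts of its coordinates in an orthonormal basis. Each coordinate has variance at most $\lambda^2$, so this record has entropy at most $\nu(\log\lambda+O(1))$. Given the record, $c$ is congruent modulo $\ker\pi$ to an integer point in a fixed ball of radius $O(\sqrt{|F|})$ in $\mathbb R^{nr|F|}$. Such a ball contains $e^{O(|F|)}$ integer points. None of the implied constants depends on $\lambda$.
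\end{proof}

Put
\[
e_\lambda(n)=2H_\lambda(n+m)-H_\lambda(2n+m)-\rho\log\lambda+mr.
\]
The next lemma says that this number limits the information shared by two adjacent blocks of layers.

\begin{lemma}\label{l:shared}
Fix $n,\lambda\ge1$ and $Q\ge0$. Let $(u,u')$ be a random element of $P(F,[-n,m))\times P(F,[0,n+m))$ with $|u|^2+|u'|^2\le Q\lambda^2|F|$ and $\pi u=\pi u'$. If $b=\pi u$ takes its values in a subgroup of rank $\nu$, then
\[
H(b)\le\nu\log\lambda+\bigl(e_\lambda(n)+Q/2+o(1)\bigr)|F|\quad\text{as }F\to\infty,
\]
uniformly in $(u,u')$.
\end{lemma}

\begin{proof}
Take $\xi=\xi(F,[-n,m))$, $\xi'=\xi(F,[0,n+m))$ and $\zeta=\xi(F,[0,m))$, independent of each other and of $(u,u')$, and put $b'=b+\zeta$. By \eqref{eq:rho}, at least $\rho|F|-\nu$ of the elements occurring in the sum $\zeta$ are independent modulo the span of the values of $b$. Hence
\begin{equation}\label{eq:pad}
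H(b')\ge H(b)+(\rho|F|-\nu)\log\lambda.
\end{equation}
On the other hand,
\begin{equation}\label{eq:mutual}
H(b')=H(\xi+b'\mid\xi,\xi')\le H(\xi+b'\mid\xi+\xi')\le H(\xi+b')+H(\xi'-b')-H(\xi+\xi').
\end{equation}
The difference $H(\xi+b')-H(\xi)=I(b';\xi+b')$ is at most the mean relative entropy of the conditional law of $\xi+b'$, given $b'$, with respect to the law of $\xi$. By \eqref{eq:KL} and data processing, it is at most $(\E|u|^2+mr\lambda^2|F|)/2\lambda^2$. The analogous bound holds for $\xi'-b'$, so
\[
H(\xi+b')+H(\xi'-b')\le H(\xi)+H(\xi')+(Q/2+mr)|F|.
\]
Finally, $\xi+\xi'$ is the sum of a copy of $\xi(F,[-n,n+m))$ and an independent variable, so its entropy is at least that of this copy. Inserting these estimates in \eqref{eq:mutual} and using \eqref{eq:pad} proves the lemma.
\end{proof}

The case $u=u'=0$ shows that $e_\lambda(n)\ge0$. By Lemma \ref{l:bounded} there is a sequence of parameters $\lambda\to\infty$ along which $H_\lambda(n)-\rho\log\lambda$ converges, for every $n\ge m$, to some $d(n)\ge0$. Along this sequence $e_\lambda(n)$ tends to
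\[
e(n)=2d(n+m)-d(2n+m)+mr\ge0.
\]
By telescoping, $\sum_{i\ge0}2^{-i-1}e(2^i)\le d(1+m)+mr$. We now fix $Q=4(2C_0\sqrt\rho+1)^2$ and let $G(n)$ be the least integer with
\begin{equation}\label{eq:G}
G(n)>\rho+(2e(n)+Q)/h_0.
\end{equation}
Then
\begin{equation}\label{eq:summable}
\sum\nolimits_{i\ge0}2^{-i}G(2^i)<\infty.
\end{equation}

\subsection{Characters shared by two blocks}
Suppose that $G=G(n)<n/2$, and put $A=[-n,-2G)$ and $B=[0,n-2G)$. Consider the $\Z\Gamma$-module $\Omega=\{(u,u')\in P^2\mid\pi u=\pi u'\}$, and write $\pi(u,u')=\pi u$ on it. We set
\[
\Omega(F)=\Omega\cap\bigl(P(F,A)\times P(F,B)\bigr),\qquad W(F)=\pi\Omega(F)=\pi P(F,A)\cap\pi P(F,B).
\]
Since $M$ has no $\Z$-torsion, we may identify $W(F)$ with a quotient lattice of $\Omega(F)$.

\begin{proposition}\label{p:sparse}
The lattice $W(F)$ is sparse for every finite $F\subset K$.
\end{proposition}

\begin{proof}
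Otherwise some $W(F_0)$ contains a nonzero dense sublattice $U$. Let $\tilde U\subset\Omega(F_0)$ be its preimage, so that $U$ is a quotient of $\tilde U$. Fix $\tilde w\in\tilde U$ with $w=\pi\tilde w\ne0$, and take $q$ from Lemma \ref{l:sums} with $\kappa=h_0/2$. We shall contradict that lemma.

\smallskip\noindent\emph{Step 1: ranks.}
Put $\rho_j=\rk_K\sum_{0\le i<j}Rt^iU$. These integers are nondecreasing and bounded by $\rho$. If $\rho_j=\rho_{j+1}$, then translation by $t$ gives $\rho_{j+1}=\rho_{j+2}$. Since $G>\rho$, we obtain
\begin{equation}\label{eq:stable}
\rho_G=\rho_{2G}\eqqcolon\rho'.
\end{equation}

\smallskip\noindent\emph{Step 2: many elements with short representatives.}
Let $\tilde N=\sum_{0\le j<G}Rt^j\tilde U$. Choose a finite set $Y\subset\tilde N\cap\ker\pi$ which generates an $R$-submodule of full rank in $\tilde N\cap\ker\pi$ and contains bases of the lattices $t^j(\tilde U\cap\ker\pi)$, $0\le j<G$. Put
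\[
\tilde U_F=\sum_{k\in F,\ 0\le j<G}kt^j\tilde U,
\]
and let $\Lambda_F$ be the orthogonal projection of $\tilde U_F$ along the span of $FY$. This is a quotient of the lattice generated by $\tilde U_F$ and $FY$. By Lemma \ref{l:rank} it has rank $(\rho'+o(1))|F|$. By the choice of $Y$, the image of each $kt^j\tilde U$ in $\Lambda_F$ is an image of $U$ under a map of norm $\le1$. Hence $\Lambda_F$ is dense, and its covering radius $\varrho$ is at most $C_0\sqrt{(\rho+o(1))|F|}$.

The map $\pi$ sends $\Lambda_F$ onto $\pi\tilde U_F$, a group of rank at least $\rho'|F|$. Give the real span of this group the quotient norm. The images of the points of $\Lambda_F$ of norm $\le(\lambda+1)\varrho$ come within $\varrho$ of every point of the ball of radius $\lambda\varrho$. Comparing volumes, we see that there are at least $\lambda^{\rho'|F|}$ distinct images. By Lemma \ref{l:lattice}(4), applied to $FY$, each of them has a preimage of norm at most $(\lambda+1)\varrho+O(\sqrt{|F|})$ in the lattice generated by $\tilde U_F$ and $FY$.

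Pick one of these images uniformly at random, take such a preimage, and add the independent sum $\sum_{k\in F,\,0\le j<G}c_{kt^j}\,kt^j\tilde w$, with coefficients as in Lemma \ref{l:sums}. This sum has norm $O(\sqrt{|F|})$. Call the result $\tilde b(F)$. The implied constants do not depend on $\lambda$ or $F$. If $\lambda$ is large, we therefore have
\begin{equation}\label{eq:b}
|\tilde b(F)|\le\tfrac12\lambda\sqrt{Q|F|}\qquad\text{and}\qquad H(\pi\tilde b(F))\ge\rho'|F|\log\lambda
\end{equation}
for all sufficiently invariant $F$.

\smallskip\noindent\emph{Step 3: adding translates.}
Fix such a $\lambda$ and an integer $T\ge2$. For $0\le s<T$ put $F_s=t^{-sG}Ft^{sG}$ and $b_s=t^{sG}\pi\tilde b(F_s)$, making all choices independently. (From here on the set defining $U$ plays no further role.) Each $F_s\to\infty$ as $F\to\infty$. For $s\ge1$, the element $t^{-(s-1)G}(b_{s-1}+b_s)$ is the image of
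\[
\tilde b(F_{s-1})+t^G\tilde b(F_s)\in P(F_{s-1}\Phi,[-n,0))\times P(F_{s-1}\Phi,[0,n)),
\]
where $\Phi\subset K$ is a finite set containing $1$ and independent of $F$. This pair has squared norm at most $Q\lambda^2|F|$. Its image lies in $\sum_{k\in F_{s-1},\,0\le j<2G}kt^jU$, which has rank $(\rho'+o(1))|F|$ by \eqref{eq:stable}. Lemma \ref{l:shared} gives
\begin{equation}\label{eq:pair}
H(b_{s-1}+b_s)\le\bigl(\rho'\log\lambda+e_\lambda(n)+Q/2+o(1)\bigr)|F|.
\end{equation}

For independent variables in an abelian group, the Kaimanovich--Vershik inequality \cite{KV} states that $H(a+b+c)-H(a+b)\le H(b+c)-H(b)$. We apply it with $a=b_0+\dots+b_{s-2}$, $b=b_{s-1}$ and $c=b_s$. By \eqref{eq:b} and \eqref{eq:pair} the terms $\rho'\log\lambda$ cancel in each increment, and so
\[
H(b_0+\dots+b_{T-1})\le\bigl(\rho'\log\lambda+T(e_\lambda(n)+Q/2)+o(1)\bigr)|F|.
\]
The sum on the left has $\sum_{k\in F,\,0\le j<TG}c_{kt^j}\,kt^jw$ as an independent summand. By Lemma \ref{l:sums} its entropy is at least $\frac12h_0TG|F|-\log2$. Let $F\to\infty$, then $T\to\infty$, and finally $\lambda\to\infty$ along the chosen sequence. We obtain $h_0G\le2e(n)+Q$, contrary to \eqref{eq:G}.
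\end{proof}

\subsection{Joining orbit segments}

\begin{lemma}\label{l:glue}
For every $\varepsilon>0$ there is an $n_0\ge1$ with the following property. If $l\ge0$ and $F$ is sufficiently invariant, depending on $l$, then for all $y_0,\dots,y_{2^l-1}\in X$ there is a $z\in X$ with
\[
\sum_{k\in F}\ \sum_{0\le j<2^ln_0}|z-y_{\lfloor j/n_0\rfloor}|_{kt^jS}\le\varepsilon\,2^ln_0|F|.
\]
\end{lemma}

\begin{proof}
We first join two points $y,y'\in X$, prescribed on the layers $[-n,0)$ and $[0,n)$ respectively, where $n$ is a large power of $2$. If $F$ is sufficiently invariant, then $W(F)$ has rank at most $(\rho+1)|F|$. Its dual is dense by Proposition \ref{p:sparse}. By Lemma \ref{l:lattice}(3), the character $y-y'$ of $W(F)$ is therefore the reduction modulo $1$ of a linear functional of norm at most $C_0\sqrt{(\rho+1)|F|}$. Pulling it back to $\Omega(F)$, we find a real vector $(v,v')$ of the same norm, supported on the basis of $P(F,A)\times P(F,B)$, such that
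\[
y(\pi u)-\langle v,u\rangle=y'(\pi u')+\langle v',u'\rangle\pmod1\quad\text{for all }(u,u')\in\Omega(F).
\]
The two sides thus define characters of $\pi P(F,A)$ and $\pi P(F,B)$ which agree on the intersection. Let $z\in X$ be a common extension.

We estimate the error on the layers in $A\cup B$ by the Cauchy--Schwarz inequality, and on the other $4G(n)$ layers trivially. This gives
\[
\sum_{k\in F}\Bigl(\sum_{-n\le j<0}|z-y|_{kt^jS}+\sum_{0\le j<n}|z-y'|_{kt^jS}\Bigr)\le2n\,\eta(n)|F|,
\]
where $2n\,\eta(n)=C_0\sqrt{2nr(\rho+1)}+2rG(n)$. After translating by a power of $t$, which replaces $F$ by a conjugate, the same estimate applies to any two adjacent intervals of length $n$.

By \eqref{eq:summable} we can choose $n_0=2^{i_0}$ with $\sum_{i\ge i_0}\eta(2^i)\le\varepsilon$. Join the $2^l$ given blocks in pairs, then join the resulting blocks in pairs, and so on. The round which joins blocks of length $2^i$ adds at most $\eta(2^i)$ to the mean error.
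\end{proof}

\begin{proof}[Proof of Theorem \ref{t:step}]
By Lemma \ref{l:closure} we may replace $M$ by its $\Z\Gamma$-torsion submodule, and then by a finitely generated submodule. Let $S$ be any finite generating set and $\varepsilon>0$, and take $n_0$ from Lemma \ref{l:glue}.

Let $p$ be a sufficiently late member of an asymptotically constant sequence of fields. Mean shadowing over $K$, applied to $(p_k)_{k\in K}$, gives a $K$-invariant coupling $(p,y_0)$ with $\E|y_0-p_{t^j}|_{t^jS}\le\varepsilon$ for $0\le j<n_0$. Choose points $y_s$, $s\ge1$, such that $(p,y_s)$ has the law of $t^{sn_0}(p,y_0)$. Since $K$ is normal,
\[
\E|y_{\lfloor j/n_0\rfloor}-p_{kt^j}|_{kt^jS}\le\varepsilon\quad\text{for all }k\in K,\ j\ge0.
\]
Put $E=\{kt^j\mid k\in F,\ 0\le j<2^ln_0\}$. Lemma \ref{l:glue} and Borel selection provide a random point $z$ with
\[
\frac1{|E|}\sum_{\gamma\in E}\E|z-p_\gamma|_{\gamma S}\le2\varepsilon.
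\]
Let $l\to\infty$, and let $F\to\infty$ so fast that $E\to\infty$ in $\Gamma$. Any weak limit point of the averages over $\gamma\in E$ of the laws of $\gamma^{-1}(p,z)$ is a $\Gamma$-invariant coupling $(p,x)$ with $\E|x-p_1|_S\le2\varepsilon$.
\end{proof}

\section{Entropy gaps and proofs of the main theorems}\label{s:gap}

Let $\ell_\Gamma(M)$ be the supremum of the number of quotients of positive entropy in a finite chain of submodules of $M$. By \eqref{eq:add} we have $\ell_\Gamma(M)\le\ell_\Gamma(N)+\ell_\Gamma(M/N)$, and $\ell_\Gamma$ does not increase under passage to subquotients. We shall bound $\ell_\Gamma$ by means of leading coefficients.

\begin{lemma}\label{l:layer}
Let $\Gamma=K\rtimes\langle t\rangle$ and $R=\Z K$. Let $f\in\Z\Gamma$ be nonzero with leading coefficient $f'\in R$, and put $M=\Z\Gamma/\Z\Gamma f$. There is a monotone map $N\mapsto\mathfrak a(N)$ from submodules of $M$ to left ideals of $R$ containing $Rf'$, with the following properties for $N\subset N'$.
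\begin{enumerate}
\item The annihilator in $R$ of each element of $\mathfrak a(N')/\mathfrak a(N)$ contains the annihilator in $R$ of some element of $N'/N$.
\item If $N'/N$ is $R$-torsion and $h_K(\mathfrak a(N')/\mathfrak a(N))=0$, then $h_\Gamma(N'/N)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying on the left by a power of $t$, we may assume that $f=f'+\sum_{-m\le j<0}t^jf_j$ with $m\ge1$. Let $a\in M$ be the class of $1$, and put $M_J=\sum_{j\in J}Rt^ja$. For $b\ge m$ define
\[
\mathfrak a_b(N)=\{g\in R\mid ga\in N+M_{[-b,0)}\}\supset Rf',\qquad\mathfrak a(N)=\bigcup\nolimits_b\mathfrak a_b(N).
\]
If $ga\in w+M_{[-b,0)}$ with $w\in N'$, and if $g'w\in N$, then $g'g\in\mathfrak a_b(N)$. This proves (1).

For (2), put $V_b=(N'\cap M_{[-b,0]})/(N\cap M_{[-b,0]})\subset N'/N$. We first show that $h_K(V_m)<\infty$. Write $V_m=I'/I$ with $I\subset I'\subset R^{m+1}$. Let $L$ be generated by a maximal set of basis vectors of $R^{m+1}$ which is independent modulo $I'$. Then $I'/I$ embeds in $R^{m+1}/(I+L)$. Since $I'/I$ is torsion, the latter is a finitely generated torsion module, so its entropy is finite.

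For $b\ge m$, reduction modulo $M_{[-b,0)}$ gives an exact sequence
\[
0\to t^{-1}V_{b-1}\to V_b\to\mathfrak a_b(N')/\mathfrak a_b(N)\to0,
\]
and $h_K(t^{-1}V_{b-1})=h_K(V_{b-1})$. As $h_K(R/Rf')<\infty$, addition and continuity of entropy show that $h_K(\mathfrak a_b(N')/\mathfrak a_b(N))$ tends to $h_K(\mathfrak a(N')/\mathfrak a(N))=0$. Hence $h_K(V_b)=o(b)$. For each $w\in N'/N$, the module $V_b$ contains $t^jw$ for $b-O(1)$ values of $j$. Lemma \ref{l:subgroup} gives $h_\Gamma(\Z\Gamma w)=0$, and (2) follows.
\end{proof}

Fix a cyclic series $\Gamma_0\lhd\dots\lhd\Gamma_l=\Gamma$. We call a module \emph{negligible} if each of its elements is annihilated by an element of $\Z\Gamma_0$ whose coefficients have greatest common divisor $1$. This property passes to subquotients.

\begin{proposition}\label{p:length}
If $f\in\Z\Gamma$ has a leading term, then $\ell_\Gamma(\Z\Gamma/\Z\Gamma f)<\infty$, and every negligible subquotient of $\Z\Gamma/\Z\Gamma f$ has entropy zero.
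\end{proposition}

\begin{proof}
We use induction on $l$. If $l=0$, the module is $\Z\Gamma_0/c\Z\Gamma_0$ with $c\ne0$, and it has a finite filtration with quotients $\F_p\Gamma_0$. All nonzero left ideals of $\F_p\Gamma_0$ have entropy $\log p$, and none of them is negligible. Both assertions follow.

For $l\ge1$ we apply Lemma \ref{l:layer} with $K=\Gamma_{l-1}$. The argument for \eqref{eq:rho} shows that $M=\Z\Gamma/\Z\Gamma f$ has finite rank over $R$. In any chain of submodules, at most $\rk_KM$ quotients are not $R$-torsion. By Lemma \ref{l:layer}(2),
\[
\ell_\Gamma(M)\le\rk_KM+\ell_K(R/Rf')<\infty.
\]
If $N'/N$ is negligible, then it is $R$-torsion, and $\mathfrak a(N')/\mathfrak a(N)$ is a negligible subquotient of $R/Rf'$ by Lemma \ref{l:layer}(1). The induction hypothesis and Lemma \ref{l:layer}(2) give $h_\Gamma(N'/N)=0$.
\end{proof}

\begin{theorem}\label{t:general}
Let $M$ be a completely positive $\Z\Gamma$-module. Suppose that $M$ has finitely many generators, each annihilated by an element with a leading term for the fixed cyclic series. Then $M$ has mean shadowing over $\Gamma$.
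\end{theorem}

\begin{proof}
We first remove the $\Z$-torsion submodule $M_0$. Write $M[n]=\{a\mid na=0\}$. An $\F_p\Gamma$-torsion element of $M[p]$ generates a submodule of entropy zero, so $M[p]$ is torsion-free over $\F_p\Gamma$. Each quotient $M[p^{k+1}]/M[p^k]$ embeds in $M[p]$. By Lemma \ref{l:closure}, $M_0$ has mean shadowing. Each of these quotients is zero or has entropy at least $\log2$, and $h_\Gamma(M)<\infty$. Hence $M_0=M[n]$ for some $n$, and $M/M_0\cong nM$ again satisfies our hypotheses. We may therefore assume that $M\ne0$ has no $\Z$-torsion.

Since $\Gamma_0$ is normal, the $\Z\Gamma_0$-torsion elements of $M$ form a $\Z\Gamma$-submodule $T$. Dividing annihilators by their contents shows that $T$ is negligible. As $M$ is a quotient of a finite sum of modules covered by Proposition \ref{p:length}, we conclude that $h_\Gamma(T)=0$ and $\ell_\Gamma(M)<\infty$. Thus $T=0$, and $M$ has mean shadowing over $\Gamma_0$ by Lemma \ref{l:closure}.

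Choose a chain $0=N_0\subset\dots\subset N_k=M$ with $k=\ell_\Gamma(M)$ and $h_i=h_\Gamma(N_i/N_{i-1})>0$. By maximality, every submodule of $N_i/N_{i-1}$ has entropy $0$ or $h_i$. Intersecting a submodule $N\subset M$ with the chain shows that $h_\Gamma(N)$ is a sum of some of the $h_i$. Hence $M$ has an entropy gap over $\Gamma$, and by Lemma \ref{l:subgroup} over every $\Gamma_i$. Now apply Theorem \ref{t:step} successively to $\Gamma_1,\dots,\Gamma_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The dual module $M$ is completely positive. By Proposition \ref{p:Bernoulli} and Lemma \ref{l:closure}, it suffices to prove mean shadowing for each finitely generated torsion submodule of $M$. Choose nonzero annihilators $f_1,\dots,f_k$ of its generators. Subgroups and finite products of poly-$\Z$ groups are poly-$\Z$. Hence $\Gamma$ has a poly-$\Z$ quotient $\Gamma/\Gamma_0$ in which the supports of all the $f_i$ embed. Every $f_i$ has a leading term for the resulting cyclic series, and Theorem \ref{t:general} applies.
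\end{proof}

\begin{proof}[Proof of Theorem \ref{t:principal}]
Let $\Delta$ be the subgroup carrying the cyclic series. If $\Delta$ is trivial, then $\lambda_f$ is a full shift. Otherwise, $\Z\Gamma/\Z\Gamma f$ is completely positive by \cite[Theorem 8.6]{CL}. By Lemma \ref{l:subgroup}, so is its $\Z\Delta$-submodule $\Z\Delta/\Z\Delta f$. Theorem \ref{t:general} and Proposition \ref{p:Bernoulli} show that the principal $\Delta$-action defined by $f$ is Bernoulli. The action $\lambda_f$ is co-induced from it, and co-induction takes Bernoulli shifts to Bernoulli shifts.
\end{proof}

\section{Examples}

\begin{example}\label{e:Grig}
Let $\mathcal G$ be Grigorchuk's torsion-free group of intermediate growth \cite{Gri}, acting on $\Z^{\mathbb N}$ as in \cite[Section 1.1]{Na}. Let $\mathcal G_n$ be the kernel of its action on the first $n$ coordinates. Elements of $\mathcal G_n$ act on the next coordinate by translations, so $\mathcal G_n/\mathcal G_{n+1}$ is torsion-free abelian. The quotient $\mathcal G/\mathcal G_n$ is finitely generated, solvable and of subexponential growth, hence polycyclic \cite{Mi}, and therefore poly-$\Z$. Since $\bigcap_n\mathcal G_n$ is trivial, Theorem \ref{t:main} applies to $\mathcal G$. This group is not elementary amenable \cite{Ch}.
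\end{example}

\begin{example}
By \cite[Corollary 6.2]{LS}, every well-balanced integer polynomial over $\mathcal G\times\Z$ or over the discrete Heisenberg group defines an intrinsically ergodic action. These actions are nonexpansive. By Theorem \ref{t:main} they are Bernoulli, and so are their symbolic representations constructed in \cite{LS}.
\end{example}

\begin{example}
Let $K$ be any countable left-orderable amenable group, let $\Gamma=K\rtimes\langle t\rangle$, and let
\[
f=ct^d+t^{d-1}f_{d-1}+\dots+f_0,\qquad 0\ne c\in\Z,\quad f_j\in\Z K.
\]
By Theorem \ref{t:principal}, $\lambda_f$ is Bernoulli if and only if it is intrinsically ergodic. For trivial $K$ this is the classical theorem for toral and solenoidal automorphisms defined by one polynomial.
\end{example}

\begin{remarks}
(1) Orderability was used only to ensure that $\Z\Gamma$ and the rings $\F_p\Gamma$ have no zero divisors. Theorem \ref{t:principal} therefore holds for every countably infinite amenable group with this property. In Proposition \ref{p:sparse} the property enters through \eqref{eq:stable}, which depends on ranks being integers.

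(2) We have not proved that completely positive entropy implies Bernoullicity for all algebraic actions of all left-orderable amenable groups. The leading term serves two purposes: it produces the entropy gap, and it ends the descent through subgroups after finitely many steps. Is $\ell_\Gamma(\Z\Gamma/\Z\Gamma f)$ finite for every left-orderable amenable group $\Gamma$ and every nonzero $f$?
\end{remarks}

\end{document}
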